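\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\delta}
\newcommand{\bb}{\mathbf b}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Singular solutions of critical elliptic systems]{Classification of positive singular solutions with small Pohozaev invariant for critical elliptic systems}
\author{Claude}
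\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cooperative critical Schr\"odinger system with an isolated singularity, in any dimension $N\ge3$ and with any number of components. Under a nondegeneracy condition satisfied by almost all coefficients, we classify the positive solutions in $\R^N\setminus\{0\}$ whose Pohozaev invariant is negative and small. Each is an infinite tower of bubbles, and is determined up to dilation by its invariant and a doubly infinite word in an explicit finite alphabet. Every word is realized by a nonnegative solution. Solutions in a punctured ball with such an invariant are asymptotic to these towers and are classified by the tail of the word. For two components we obtain a dichotomy with an explicit threshold: either all singular solutions in $\R^N\setminus\{0\}$ are multiples of Fowler solutions, or they are chaotic. In dimension three the second alternative always holds.
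\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the isolated singularities of the system
\begin{equation}\label{sys}
-\Delta u_i=\sum_{j=1}^m\beta_{ij}u_i^{p-1}u_j^{p}\quad\text{in }\Omega\setminus\{0\},\qquad i=1,\dots,m,
\end{equation}
where $\Omega$ is $\R^N$ or the ball $B_2$, $N\ge3$, $\beta_{ij}=\beta_{ji}>0$, and $p=\frac N{N-2}$, so that $2p$ is the critical Sobolev exponent. Solutions are of class $C^2$, and $u=(u_1,\dots,u_m)$ is called positive if all its components are. For $m=2$ we write $\mu_i=\beta_{ii}$ and $\beta=\beta_{12}$.

Put $\dd=\frac{N-2}2$ and $F(u)=\frac1{2p}\sum_{i,j}\beta_{ij}u_i^pu_j^p$. The system reads $-\Delta u=\nabla F(u)$, and it is invariant under the dilations $u\mapsto\lambda^\dd u(\lambda\,\cdot)$. The associated Pohozaev invariant
\[
D(u)=\int_{\partial B_r}\Big(\dd\,u\cdot\partial_\nu u-\frac r2|\nabla u|^2+r|\partial_\nu u|^2+rF(u)\Big)
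\]
does not depend on $r$. For a single equation this number describes the singularity completely, by the work of Fowler and of Caffarelli, Gidas and Spruck.

\begin{Theorem}[\cite{CGS,Fowler}]\label{thA}
Let $m=1$. A positive solution in $\R^N\setminus\{0\}$ with $D(u)<0$ is radial, $|x|^\dd u$ is periodic in $\log|x|$, and $u$ is determined by $D(u)$ up to dilation. A positive solution in $B_2\setminus\{0\}$ with a nonremovable singularity has $D(u)<0$ and is asymptotic at $0$ to one of these Fowler solutions.
\end{Theorem}

Similar classifications are known for higher order equations \cite{FK,Konig}, for the critical Lane--Emden system \cite{HJZZ}, and for the rotation invariant system $-\Delta u=|u|^{2p-2}u$ \cite{COS,GKS}.

The study of \eqref{sys} with $m=2$ was begun by Chen and Lin \cite{CL}. They showed that singular solutions in $\R^N\setminus\{0\}$ are radial and have $D<0$. They asked whether a solution with two singular components must be \emph{synchronized}, that is, a constant vector times a Fowler solution. Chen, Yang and Yu \cite{CYY} proved asymptotic symmetry, pointwise bounds and removability results in a punctured ball. They left the classification of singular solutions open, and reported numerical evidence that these solutions need not be periodic. For $N=4$, Chen, Wei and Yang \cite{CWY} recently proved synchronization when $\beta\ge\min\{\mu_1,\mu_2\}$. For smaller $\beta$ they found non-synchronized periodic and quasiperiodic solutions near a constant profile, under nonresonance and twist conditions. For $\beta$ near $0$ they also found solutions homoclinic to a semitrivial periodic one. As far as we know, the set of all solutions with a given invariant has not been determined in any of these non-synchronized situations.

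Our aim is to determine this set when $D$ is negative and small. The answer is expressed in terms of the bubbles
\[
\mathcal U_\lambda(x)=[N(N-2)]^{\dd/2}\Big(\frac\lambda{\lambda^2+|x|^2}\Big)^{\dd}.
\]
A \emph{type} is a nonzero vector $b\in[0,\infty)^m$ with $\nabla F(b)=b$; then $b\,\mathcal U_\lambda$ solves \eqref{sys} in $\R^N$. Let $S(b)$ be the set of indices of the nonzero components of $b$. We call $b$ \emph{admissible}
\begin{itemize}
\item always, if $N=3$;
\item when $\sum_j\beta_{ij}b_j^2\le1$ for every $i\notin S(b)$, if $N=4$;
\item when $S(b)=\{1,\dots,m\}$, if $N\ge5$.
\end{itemize}
The set of admissible types is denoted by $\cB$. A type $b\in\cB$ is \emph{nondegenerate} if $1$ is not an eigenvalue of $\nabla^2F(b)$. For almost every matrix $(\beta_{ij})$, the set $\cB$ is finite and all its elements are nondegenerate (Lemma \ref{generic}).

Finally, $u$ is a \emph{$\sigma$-tower with code} $\bb=(b_k)_{k\in\Z}$ if there are scales $\lambda_k>0$ with $\lambda_{k+1}\le\sigma\lambda_k$ such that
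\[
\Big|u(x)-\sum_{k\in\Z}b_k\,\mathcal U_{\lambda_k}(x)\Big|\le\sigma|x|^{-\dd}\quad\text{for all }x\ne0.
\]
Our main result is the following.

\begin{theorem}[Global classification]\label{th1}
Let $N\ge3$, $m\ge1$, and let $\cB_0\subset\cB$ be a finite set of nondegenerate types. For every sufficiently small $\sigma>0$ there is $D_0>0$ such that the following hold for $-D_0<D<0$.
\begin{itemize}
\item[(1)] For every $\bb\in\cB_0^{\Z}$ there is, up to dilation, exactly one nonnegative radial solution in $\R^N\setminus\{0\}$ that has invariant $D$ and is a $\sigma$-tower with code $\bb$. Its $i$-th component is positive if $i\in\bigcup_kS(b_k)$, and is identically zero otherwise.
\item[(2)] The set $\cM_D$ of all these solutions is compact in $C_{loc}(\R^N\setminus\{0\})$. The dilation flow on $\cM_D$ is topologically conjugate to a suspension of the full shift on $\cB_0^\Z$, with roof function comparable to $|\log|D||$.
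\item[(3)] If $\cB_0=\cB$, then every positive solution in $\R^N\setminus\{0\}$ with invariant $D$ belongs to $\cM_D$.
\end{itemize}
\end{theorem}

Thus, when all admissible types are nondegenerate, positive solutions with invariant $D$ modulo dilation are in bijection with the words that involve every component, modulo shift. The second half of Theorem \ref{thA} takes the following form.

\begin{theorem}[Local classification]\label{th2}
Assume that every admissible type is nondegenerate. Let $\cB_0=\cB$ and $-D_0<D<0$. There is $\gamma>0$ such that every positive solution $u$ in $B_2\setminus\{0\}$ with invariant $D$ satisfies
\[
|u(x)-u^*(x)|\le C|x|^\gamma|u^*(x)|\quad\text{near }0
\]
for some $u^*\in\cM_D$. Two elements of $\cM_D$ are asymptotic to each other at $0$, after a dilation, if and only if their codes agree for all large $k$, after a shift.
\end{theorem}

For two components the alphabet can be computed for all parameters. Assume $\mu_1\le\mu_2$ and define
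\[
\beta_*=\sup_{s>1}\frac{\mu_1s^{p-1}-\mu_2s^{1-p}}{s-s^{-1}},\qquad
\beta^*=\inf_{s>1}\frac{\mu_2s^{2}-\mu_1s^{-2}}{s-s^{-1}}.
\]
Then $\beta_*=+\infty$ for $N=3$, $\beta_*=\mu_1$ for $N=4$, and $0<\beta_*<\infty$ for $N\ge5$. The number $\beta^*$ is used only for $N=3$.

\begin{theorem}[Synchronization or chaos]\label{th3}
Let $m=2$ and $N\ge3$.
\begin{itemize}
\item[(1)] If $\beta\ge\beta_*$, then every positive solution in $\R^N\setminus\{0\}$ with $D<0$ is synchronized.
\item[(2)] If $\beta<\beta_*$, then Theorem \ref{th1} applies with an alphabet $\cB_0$ of at least two types. Except when $N=3$ and $\beta=\beta^*$, one can take $\cB_0=\cB$, so that Theorem \ref{th2} applies too. In that case $\cB$ has five elements if $N=3$ and $\beta>\beta^*$, and three elements otherwise.
\end{itemize}
\end{theorem}

Part (1) is the elementary half, included to show that the threshold is exact. For $N=4$ it is due to \cite{COS,CWY}. Part (2) confirms the complicated behavior anticipated in \cite{CYY}, in a strong form.

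\begin{corollary}\label{cor}
Let $m=2$, $\beta<\beta_*$ and $-D_0<D<0$. Then:
\begin{itemize}
\item[(1)] There is a continuum of positive solutions with invariant $D$, no two of which are asymptotic at $0$, even after dilation.
\item[(2)] The dilation flow on $\cM_D$ has positive topological entropy. Its periodic orbits form a countable family and are dense.
\item[(3)] There is a positive solution that has every element of $\cM_D$ as a blow-up limit at $0$.
\end{itemize}
\end{corollary}

By (3), every continuous conserved quantity is constant on $\cM_D$. So the second invariant used in \cite{COS,GKS} has no analogue that could distinguish these solutions. Also, for $N=3,4$ the solution in (3) satisfies
\[
0=\liminf_{x\to0}|x|^\dd u_i(x)<\limsup_{x\to0}|x|^\dd u_i(x),\qquad i=1,2.
\]
Hence the lower bound $u_i\ge c|x|^{-\dd}$, conjectured in \cite{CL} for solutions with two singular components, fails for all parameters when $N=3$ and for all $\beta<\mu_1$ when $N=4$. For $N=4$ and small $\beta$, its failure can also be seen from \cite[Theorem 1.3]{CWY}.

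We do not classify the solutions with large $|D|$ when $\beta<\beta_*$. Some restriction on $D$ is unavoidable in Theorem \ref{th1}(3): the set $\cM_D$ is one-dimensional, so it cannot contain the invariant tori of \cite{CWY}.

Let us describe the proof and its background. In Emden--Fowler variables the bubbles are homoclinic loops of a Hamiltonian saddle. Symbolic dynamics near a bouquet of such loops goes back to Turaev and Shilnikov \cite{TS}; see Bolotin and MacKay \cite{BM} for equal eigenvalues and \cite{ST} for loops in transverse invariant planes. When no two consecutive types are orthogonal, the existence and uniqueness in Theorem \ref{th1}(1) are of this known kind. We use a Lyapunov--Schmidt reduction, as was done for finite towers in \cite{DDM}. Finite towers with alternating components appear, for a competitive system, in \cite{PST}.

The main difficulty is that for $N=3,4$ neighboring bubbles may have disjoint supports, and then their leading interaction vanishes. For $N=3$ the interaction with second neighbors may even be the dominant one. The equations for the scales are then neither diagonal nor uniformly invertible. We obtain existence from a lower bound for the energy that rests only on positivity (Lemma \ref{size}). We obtain uniqueness by proving that the infinite system for the scales is strictly monotone (Propositions \ref{convex} and \ref{stable}). For $N=3$ this monotonicity is decided by a logarithmic factor in a lower order term.

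Section 2 reduces the problem to an ODE and identifies the possible bubbles. Towers are constructed in Section 3 and shown to be unique in Section 4. Theorems \ref{th1} and \ref{th2} are proved in Section 5, and Theorem \ref{th3} and Corollary \ref{cor} in Section 6. The letters $c,C$ stand for positive constants that may change from line to line. Inequalities between vectors are componentwise, and $F_i=\partial_iF$.

\section{Asymptotic symmetry and solutions with zero energy}

For $m=2$ the next proposition is contained in \cite{CL,CYY}. We give a proof for all $m$ by the method of moving spheres, following \cite{CJSX,LZ}. Let $\bar u$ denote the spherical average of $u$.

\begin{proposition}\label{sym}
\textup{(1)} A positive solution in $\R^N\setminus\{0\}$ with $D(u)\neq0$ is radial.

\textup{(2)} A positive solution in $B_2\setminus\{0\}$ satisfies $|u(x)|\le C|x|^{-\dd}$ and $u_i(x)=(1+O(|x|))\bar u_i(|x|)$ near $0$.
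\end{proposition}

\begin{proof}
We use that nonnegative superharmonic functions extend across isolated points. For $0<\lambda<|x|$, the Kelvin transform
\[
u^{x,\lambda}(y)=\Big(\frac\lambda{|y-x|}\Big)^{N-2}u\Big(x+\frac{\lambda^2(y-x)}{|y-x|^2}\Big)
\]
solves the system outside $B_\lambda(x)$.

\emph{Step 1.} Let $u$ be as in (2) and $0<\lambda_0\le|x|<\frac12$. Suppose $u^{x,\lambda}<u$ on $\partial B_1$ for all $\lambda<\lambda_0$. We claim that $u^{x,\lambda}\le u$ in $B_1\setminus(B_\lambda(x)\cup\{0\})$ for these $\lambda$.

Choose $r_0$ so that $r^\dd u_i(x+r\theta)$ increases on $(0,r_0]$ for all $i$ and all unit vectors $\theta$. For small $\lambda$ this gives the claim where $|y-x|\le r_0$. Elsewhere it follows from $u^{x,\lambda}=O(\lambda^{N-2})$ and $u_i\ge\min_{\partial B_1}u_i$. If the claim holds for some $\lambda<\lambda_0$, then $u_i-u_i^{x,\lambda}$ is superharmonic, because $F_i$ is increasing. It is therefore positive off $\partial B_\lambda(x)$, has a positive lower limit at $0$, and has a positive normal derivative on $\partial B_\lambda(x)$. So the claim persists for slightly larger $\lambda$, and it is proved. Differentiating on $\partial B_\lambda(x)$, we obtain
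\begin{equation}\label{ms}
\dd u_i(y)+(y-x)\cdot\nabla u_i(y)\ge0\quad\text{for }|y-x|<\lambda_0.
\end{equation}

\emph{Step 2.} In case (1), $u$ is unbounded near $0$, since otherwise $D(u)=0$. If $u^{x,\lambda}\le u$ outside $B_\lambda(x)$ and one component of the difference vanishes identically, then $F_i(u)=F_i(u^{x,\lambda})$. This forces $u=u^{x,\lambda}$, which is bounded near $0$, a contradiction. So each component of the difference is positive and, like $u_i$, is at least $c|y|^{2-N}$ at infinity. The argument of Step 1 therefore applies in $\R^N$ and gives \eqref{ms} with $\lambda_0=|x|$ for all $x\ne0$. By continuity we may take $x=\frac y2+z$ with $z\perp y$, so that
\begin{equation}\label{tang}
z\cdot\nabla u_i(y)\le\dd u_i(y)+\tfrac12y\cdot\nabla u_i(y).
\end{equation}
Since $z$ is arbitrary, $u$ is radial.

\emph{Step 3.} Suppose that $|x|^\dd|u|$ is unbounded near $0$ in case (2). The usual point selection gives $x_n\to0$ such that $\rho_n=|u(x_n)|^{-1/\dd}=o(|x_n|)$ and $\rho_n^\dd u(x_n+\rho_n\,\cdot)$ converges in $C^1_{loc}$ to a nonzero entire solution $u^\infty\ge0$. Fix $z\in\R^N$ and $r>0$, and take $x=x_n+\rho_nz$, $\lambda_0=r\rho_n$. Then $u^{x,\lambda}=O(\rho_n^\dd)$ on $\partial B_1$, so Step 1 applies for large $n$. In the limit, $\dd u_i^\infty(y)+(y-z)\cdot\nabla u_i^\infty(y)\ge0$ for all $y,z$. Hence $u^\infty$ is constant, which is impossible.

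\emph{Step 4.} By Step 3, $u^{x,\lambda}=O(|x|^\dd)$ on $\partial B_1$ for $\lambda<|x|$. So \eqref{ms} holds with $\lambda_0=|x|$ whenever $|x|\le r_1$, for some $r_1>0$. Taking $|x-y|=|y|/2$ gives $|y||\nabla u_i(y)|\le2\dd u_i(y)$ for small $y$. Then \eqref{tang} with $|z|=r_1/2$ shows that the tangential gradient of $\log u_i$ is bounded. This proves (2).
\end{proof}

Put $A=-\frac{d^2}{dt^2}+\dd^2$. For radial $u$, the function $v(t)=e^{-\dd t}u(e^{-t})$ satisfies
\begin{equation}\label{ode}
Av=\nabla F(v),\qquad E(v):=\tfrac12|v'|^2-\tfrac{\dd^2}2|v|^2+F(v)=\frac{D(u)}{|\mathbb S^{N-1}|}.
\end{equation}
Nonnegative solutions of \eqref{ode} are bounded in terms of $E$. Dilations become translations, and $\mathcal U_\lambda$ becomes $U(t+\log\lambda)$, where $U(t)=[\dd(\dd+1)]^{\dd/2}(\cosh t)^{-\dd}$.

For a positive solution in $B_2\setminus\{0\}$, set $\bar v(t)=e^{-\dd t}\bar u(e^{-t})$. By Proposition \ref{sym}(2), $\bar v$ is bounded as $t\to+\infty$ and
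\begin{equation}\label{avg}
A\bar v_i=(1+O(e^{-t}))F_i(\bar v),\qquad E(\bar v)(t)=\frac{D(u)}{|\mathbb S^{N-1}|}+O(e^{-t}).
\end{equation}
Indeed, by elliptic estimates $e^{-\dd t}u(e^{-t}\theta)-\bar v(t)$ tends to $0$ in $C^1$. This identifies the limit of $E(\bar v)$, and the first relation gives $E(\bar v)'=O(e^{-t})$.

If $v$ and $Av$ are bounded on $\R$, then $v=G*Av$ with $G(t)=e^{-\dd|t|}/(2\dd)$, and
\begin{equation}\label{green}
(\dd v\pm v')(t)=\int_0^\infty e^{-\dd s}Av(t\pm s)\,ds.
\end{equation}
In particular, each component of a nonnegative solution of \eqref{ode} either vanishes identically or satisfies $|v_i'|<\dd v_i$.

\begin{lemma}\label{cone}
Let $N\ge5$. There is $\kappa>0$ such that every positive solution of \eqref{ode} takes values in the cone
\[
K=\Big\{z\ge0:\ z_i\ge\kappa\sum\nolimits_jz_j\text{ for all }i\Big\}.
\]
If $D(u)<0$, the same is true of every limit of translates $\bar v(\cdot+t_n)$ with $t_n\to+\infty$.
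\end{lemma}

\begin{proof}
Let $s=\sum_jv_j$ and $\theta=v_i/s$. Since $p<2$, for a suitable $\kappa$ we have
\[
(s^2\theta')'\le s^{2p}(C\theta-c\theta^{p-1})<0\quad\text{wherever }\theta<\kappa.
\]
Thus $\min\{\theta,\kappa\}$ is positive and concave in the variable $\int s^{-2}dt$, which ranges over $\R$. So it is constant, and the constant must be $\kappa$. For $\bar v$ the same argument on a half-line shows that $\theta$ is bounded below. The limits have nonzero energy, so they are positive solutions, and the first assertion applies.
\end{proof}

Let $\cX$ be the set of nonnegative solutions of \eqref{ode} on $\R$ that take values in $K$ if $N\ge5$, and that satisfy
\begin{equation}\label{form}
\int(\phi')^2+\phi^2\ge\int\Big(\sum_j\beta_{ij}v_j^2\Big)\phi^2\quad\text{for all }i\text{ and }\phi\in C_c^\infty(\R)
\end{equation}
if $N=4$. The set $\cX$ is closed under translations and locally uniform limits. It contains all positive solutions, and all limits of translates of $\bar v$ when $D(u)<0$. For $N=4$ this is because $v_i$, respectively $\bar v_i$, is a positive solution of the linear equation associated with \eqref{form}, in the second case up to a factor $1+O(e^{-t})$.

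For $m=2$ the following lemma is essentially \cite[Theorem 1.1]{CL}. We use instead a pointwise estimate in the spirit of Modica \cite{Modica}.

\begin{lemma}\label{zero}
If $v\in\cX$ and $E(v)=0$, then $v=0$ or $v=bU(\cdot-a)$ for some $b\in\cB$ and $a\in\R$.
\end{lemma}

\begin{proof}
Discard the vanishing components. Put $z_i=v_i'/(\dd v_i)\in(-1,1)$, $g_{ij}=\beta_{ij}v_i^{p-2}v_j^p$ and
\[
y_i=-z_i'-(1-z_i^2)=\frac1\dd\sum_jg_{ij}-(\dd+1)(1-z_i^2).
\]
These functions are bounded, because $p\ge2$ or $v$ takes values in $K$. From $g_{ij}'=g_{ij}\big((\dd+1)(z_j-z_i)+2z_i\big)$ we get $y_i'=p\sum_jg_{ij}(z_j-z_i)-2\dd z_iy_i$, and then
\begin{equation}\label{P}
y_i''=(4-2\dd)z_iy_i'+2\dd y_i(y_i+1+3z_i^2)+p\sum_jg_{ij}\big[(\dd+2)(z_j-z_i)^2+y_i-y_j\big].
\end{equation}
At a maximum of $y_i(t)-\nu\sqrt{1+t^2}$ over $i$ and $t$, we have $|y_i'|\le\nu$, $y_i''\le\nu$ and $y_i\ge y_j$. Letting $\nu\to0$ in \eqref{P} shows that all $y_i\le0$. On the other hand,
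\[
\sum_iv_i^2y_i=\frac{2(\dd+1)}{\dd^2}E(v)=0.
\]
So $y_i\equiv0$, and \eqref{P} gives $z_i=z_j$. Hence $z_i=-\tanh(t-a)$ and $v=bU(\cdot-a)$ for a type $b$. It is admissible because $v\in\cX$; for $N=4$, test \eqref{form} with $U(\cdot-a)$.
\end{proof}

\begin{lemma}\label{generic}
If every admissible type is nondegenerate, then $\cB$ is finite. This is the case for almost every $(\beta_{ij})$.
\end{lemma}

\begin{proof}
The set $\cB$ is compact, since $2pF(b)=|b|^2$ and $\cB\subset K$ for $N\ge5$. Nondegenerate types are isolated. This proves the first claim.

Fix a support $S$ and the off-diagonal coefficients. The equations for a type with support $S$ read
\[
\beta_{ii}=b_i^{2-2p}-\sum_{j\in S\setminus\{i\}}\beta_{ij}b_i^{-p}b_j^p,\qquad i\in S.
\]
The $S\times S$ block of $\nabla^2F(b)-I$ is invertible exactly at the regular points of the right-hand side, so Sard's theorem applies. The rest of $\nabla^2F(b)$ is zero for $N=3$. For $N=4$ it is diagonal with entries $\sum_{j\in S}\beta_{ij}b_j^2$, $i\notin S$, and these differ from $1$ for almost all $(\beta_{ij})_{j\in S}$.
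\end{proof}

\section{Existence of towers}

We extend $F$ to a nonnegative, positively homogeneous function on $\R^m$ with locally H\"older continuous Hessian. For $N=3$ we replace each $u_i$ by $u_i^+$. For $N=4$ we keep the polynomial. For $N\ge5$ we multiply $F$ by a smooth homogeneous cutoff that is supported in the open orthant and equals $1$ on a conic neighborhood of $K$. Put $\cN(v)=Av-\nabla F(v)$, so that
\begin{equation}\label{dE}
E(v)'=-v'\cdot\cN(v).
\end{equation}

Let $\cB_0$ be as in Theorem \ref{th1} and $\bb\in\cB_0^\Z$. Let $(t_k)_{k\in\Z}$ be an increasing sequence whose gaps $L_k=t_{k+1}-t_k$ are large and form a bounded sequence $L$. We use the notation
\begin{gather*}
S_k=S(b_k),\quad U_k=U(\cdot-t_k),\quad W_k=b_kU_k,\quad V=\sum_kW_k,\\
w_k(t)=e^{-\dd|t-t_k|},\quad w=\sum_kw_k,\quad x_{jk}=e^{-\dd|t_j-t_k|},\quad x_k=x_{k,k+1},\\
X=\sup_kx_k,\quad s_k=\tfrac12(t_k+t_{k+1}),\quad I_k=[s_{k-1}-1,s_k+1].
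\end{gather*}
We write $j\sim l$ if $S_j\cap S_l\ne\emptyset$. Constants are independent of $\bb$ and $L$, and in this section $o(1)$ refers to $X\to0$. Note that $U_k$ is comparable to $w_k$, that its first two derivatives are $O(w_k)$, and that
\begin{equation}\label{elem}
w_jw_l\le x_{jl},\qquad w\le Cw_k\ \text{ on }I_k,\qquad\int w_jw_lw^a\le C_a|l-j|x_{jl}
\end{equation}
for $j\ne l$ and $a>0$. Fix an odd $\zeta\in C_c^\infty(-1,1)$ with $\int\zeta U'\ne0$, and set $Z_k=b_k\zeta(\cdot-t_k)$. The $L^2(\R)$ product is written $\ip\cdot\cdot$.

\begin{lemma}\label{linear}
There are $\theta_0,\gamma_0\in(0,1)$ with the following property. If $X\le\theta_0$ and the matrix function $J$ satisfies $\|J-\nabla^2F(V)\|_\infty\le\theta_0$, then
\[
\mathbb L(\varphi,\alpha)=\Big(A\varphi-J\varphi-\sum_k\alpha_kZ_k,\ \big(\ip\varphi{Z_k}\big)_k\Big)
\]
is an isomorphism from $W^{2,r}\times\ell^r$ onto $L^r\times\ell^r$ for $r=2,\infty$, with uniformly bounded inverse. If $r=\infty$ and $\mathbb L(\varphi,\alpha)=(h,0)$, then
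\begin{equation}\label{weight}
|\varphi(t)|+|\varphi'(t)|\le C\sup_se^{-\gamma_0|t-s|}|h(s)|.
\end{equation}
\end{lemma}

\begin{proof}
Consider first one bubble $bU$. The $S(b)\times S(b)$ block of $\nabla^2F(b)$ has positive entries and the positive eigenvector $b$. So its largest eigenvalue is $2p-1$, and it is simple. The eigenvalues of the remaining block lie in $[0,1)$. By Sturm's theorem, the first two eigenvalues of $A\phi=\mu U^{2p-2}\phi$ are $1$ and $2p-1$, with eigenfunctions $U$ and $U'$. By nondegeneracy, the bounded kernel of $A-\nabla^2F(bU)$ is therefore spanned by $bU'$.

Let $\mathbb L_k$ be the analogue of $\mathbb L$ with $J=\nabla^2F(W_k)$ and the single function $Z_k$. It is Fredholm of index zero. Pairing with $W_k'$ shows that it is injective, hence invertible.

Choose cutoffs with $\sum\chi_k^2=1$ and $|\chi_k'|+|\chi_k''|=o(1)$, such that $\chi_k$ is supported in $(t_{k-1}+\frac13L_{k-1},\,t_{k+1}-\frac13L_k)$. For data $(h,q)$, put $(\varphi_k,\alpha_k)=\mathbb L_k^{-1}(\chi_kh,q_k)$ and $\mathbb P(h,q)=(\sum\chi_k\varphi_k,\alpha)$. The commutators $[A,\chi_k]$ are small, and $V-W_k=o(1)$ on the support of $\chi_k$. Hence $\mathbb{LP}$ and $\mathbb{PL}$ differ from the identity by $O(\theta_0)+o(1)$ in norm, and $\mathbb L$ is invertible. Finally, conjugation by $\exp(-\gamma_0\sqrt{1+(\cdot-t)^2})$ changes $\mathbb L$ by $O(\gamma_0)$. This gives \eqref{weight}.
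\end{proof}

Fix $\sigma_1>0$ so that $|z-V(t)|\le\sigma_1$ implies $|\nabla^2F(z)-\nabla^2F(V(t))|\le\theta_0$. We call $v$ \emph{centered} if $\|v-V\|_\infty\le\sigma_1$ and $\ip v{Z_k}=0$ for all $k$. Suppose $v,\tilde v\in W^{2,\infty}$ are centered and $\cN(v)-\cN(\tilde v)=h+\sum\alpha_kZ_k$ with $\alpha$ bounded. Then Lemma \ref{linear}, with $J$ an average of Hessians, gives
\begin{equation}\label{compare}
|v-\tilde v|(t)+|v'-\tilde v'|(t)\le C\sup_se^{-\gamma_0|t-s|}|h(s)|.
\end{equation}

\begin{lemma}\label{reduce}
For small $X$ there is a unique centered $v=v^{\bb,L}$ with $\cN(v)=\sum\alpha_kZ_k$ for some $\alpha\in\ell^\infty$. The remainder $R=v-V$ satisfies
\begin{equation}\label{rem}
\|R\|_{W^{2,\infty}}+\|\alpha\|_\infty\le C\Big(\|\cN(V)\|_\infty+\sup_k|\ip V{Z_k}|\Big)=o(1),
\end{equation}
and $|R|\le o(1)w$. Moreover $v\ge0$, the extension of $F$ agrees with $F$ along $v$, and
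\begin{equation}\label{pos}
\tfrac12F_i(v)\le Av_i\le2F_i(v),\qquad v_i\ge cw_k\ \text{ if }i\in S_k.
\end{equation}
If $i\notin\bigcup_kS_k$, then $v_i\equiv0$.
\end{lemma}

\begin{proof}
Existence and \eqref{rem} follow from Lemma \ref{linear} and the contraction principle. Uniqueness follows from \eqref{compare}.

Since $|v|\le Cw+o(1)$, we have $|Av|\le Cw^{2p-1}+o(1)|v|+o(1)\sum|Z_k|$. Now $G*w^a\le Cw^{\min\{a,1\}}$ for $0<a\ne1$. Fix $\theta\in(\frac1{2p-1},1)$. The supremum of $|v|/w^\theta$ is finite because $L$ is bounded. By $v=G*Av$, it is at most $C$ plus $o(1)$ times itself. So $|v|\le Cw^\theta$, and a second application of $G$ gives $|v|\le Cw$. Thus $AR$ is both $o(1)$ and $O(w^{2p-1})$. Hence $|AR|\le o(1)w^p$ and $|R|\le o(1)w$.

On the support of the $i$-th component of $Z_k$ we have $F_i(v)\ge c$. So the first part of \eqref{pos} holds wherever $F_i(v)\ge0$. We next prove $v\ge0$ and the last assertion.

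For $N\ge5$, $V$ takes values in $K$ and $|R|\le o(1)|V|$, which suffices. For $N=3$ the extension has $F_i\ge0$, so $v_i=G*Av_i\ge0$. If in addition $i\notin\bigcup S_k$, then $v_i=o(1)$ and $v_i\le CG*v_i^2$, so $v_i\equiv0$.

Let $N=4$ and $g=\sum_j\beta_{ij}v_j^2$. On $I_k$ we have $g=\kappa_kU_k^2+o(1)$. Here $\kappa_k=1$ if $i\in S_k$. Otherwise $\kappa_k\le1-2a$ for a fixed $a>0$, by admissibility and nondegeneracy. Let $O$ be the complement of the intervals $[t_k-2,t_k+2]$ with $i\in S_k$. Then $v_i>0$ outside $O$, and $Av_i=gv_i$ in $O$. Put $y=a+\sum_{k:\,i\notin S_k}U_k$. On $I_k$ with $i\notin S_k$,
\[
Ay-gy\ge a(1-U_k^2)+2aU_k^3-o(1)\ge a/4,
\]
as one sees by separating the cases $U_k^2\le\frac12$ and $U_k^2>\frac12$. The same bound holds on $I_k\cap O$ with $i\in S_k$, because $U(2)^2<\frac12$. The maximum principle for the bounded function $v_i/y$ gives $v_i\ge0$, and $v_i\equiv0$ if $O=\R$.

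Finally, $Av_i\ge0$ and \eqref{green} give $|v_i'|\le\dd v_i$, which implies the second part of \eqref{pos}.
\end{proof}

By \eqref{dE}, $E(v)$ is constant on $[t_k+1,t_{k+1}-1]$. We denote its value there by $-T_k(L)$. Then $T_k-T_{k-1}=\alpha_k\ip{v'}{Z_k}$, and $\ip{v'}{Z_k}\ne0$. Hence
\begin{equation}\label{redeq}
v^{\bb,L}\text{ solves \eqref{ode} with }E=-\e\quad\Longleftrightarrow\quad T_k(L)=\e\ \text{ for all }k.
\end{equation}

\begin{lemma}\label{size}
Let $Q_k=L_kx_k^p+\sup\{x_{jl}:\ j\le k<l,\ j\sim l\}$, with $\sup\emptyset=0$. For small $X$ we have $cQ_k\le T_k\le Cx_k$.
\end{lemma}

\begin{proof}
Put $P^\pm=(\dd v\pm v')(s_k)$. Then $0\le P_i^\pm\le Cx_k^{1/2}$ and
\begin{equation}\label{PP}
2T_k=P^+\cdot P^--2F(v(s_k)),\qquad0\le F(v(s_k))\le Cx_k^p.
\end{equation}
This gives the upper bound.

If $j\le k<l$ and $i\in S_j\cap S_l$, then \eqref{green} and \eqref{pos} give $P_i^-\ge cw_j(s_k)$ and $P_i^+\ge cw_l(s_k)$. So $P^+\cdot P^-\ge cx_{jl}$. If $i\in S_k$, then $P_i^-\ge cx_k^{1/2}$ and $F_i(v)\ge cw_k^{p-1}w_{k+1}^p$. Therefore
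\[
P_i^+\ge cx_k^{-1/2}\int_{s_k}^{t_{k+1}}(w_kw_{k+1})^p\ge cL_kx_k^{p-1/2}.
\]
Thus $P^+\cdot P^-\ge cQ_k$. This absorbs the last term in \eqref{PP}, since $L_k$ is large.
\end{proof}

\begin{proposition}\label{exist}
For small $\e>0$ and every $\bb\in\cB_0^\Z$, there is $L$ with $T_k(L)=\e$ and $\e^2\le x_k\le\e^{1/p}$ for all $k$.
\end{proposition}

\begin{proof}
Normalize $t_0=0$, and write the condition on $x_k$ as $L_k\in[L^-,L^+]$. By the Arzel\`a--Ascoli theorem and the uniqueness in Lemma \ref{reduce}, each $T_k$ is continuous on $[L^-,L^+]^\Z$ in the product topology. By Lemma \ref{size}, $T_k>\e$ if $L_k=L^-$, and $T_k<\e$ if $L_k=L^+$. Let $\pi$ be the nearest point projection onto $[L^-,L^+]$. By the Schauder--Tychonoff theorem, the map $L\mapsto(\pi(L_k+T_k(L)-\e))_k$ has a fixed point. No coordinate of it can be an endpoint, so $T_k=\e$ for all $k$.
\end{proof}

\section{Uniqueness of towers}

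In this section $\Lambda=|\log\e|$, and $o(1)$ refers to $\e\to0$, uniformly in $\bb$ and $L$. We call $L$ \emph{balanced} if Lemmas \ref{reduce} and \ref{size} apply and $\e/2\le T_k(L)\le2\e$ for all $k$. By Lemma \ref{size}, a balanced sequence satisfies
\begin{equation}\label{region}
c\Lambda\le L_k\le C\Lambda,\qquad X^p\le C\e/\Lambda,\qquad x_{jl}\le C\e\ \text{ if }j\sim l,\ j\ne l.
\end{equation}
These are linear inequalities in $L$, so they also hold on the segment joining two balanced sequences. By geometric decay they imply $\sum_{n\sim j,\,n\ne j}x_{jn}\le C\e$. We set
\[
\begin{array}{llll}
\rho=(\e/\Lambda)^{1/2},&\e_*=\e,&\omega_{jk}=x_{jk}^{p/2}&\text{if }N\ge4,\\[1mm]
\rho=\e^{2/3},&\e_*=\e^{3/2},&\omega_{jk}=x_{jk}^2+\e^{9/10}x_{jk}^{1/10}&\text{if }N=3.
\end{array}
\]
Then $\sum_{j\ne k}\omega_{jk}\le C\rho$. Also $X\le C\rho$ for $N\ge4$, and $X\le C\e^{1/3}$ for $N=3$. We write
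\[
v=v^{\bb,L},\qquad\cL=A-\nabla^2F(v),\qquad Y_j=W_j',\qquad z_S=\sum_{i\in S}z_i.
\]

\begin{lemma}\label{fine}
Assume \eqref{region}. Then $\|R\|_{W^{2,\infty}}+\|\alpha\|_\infty\le C\rho$, and
\[
|\cL Y_j|\le C\omega_{jk}w^a\quad\text{on }I_k\text{ for }j\ne k,\qquad a=\min\{1,p-1\}.
\]
For $N=3$ we also have $|R'|+|R''|\le C\Lambda\rho w$.
\end{lemma}

\begin{proof}
Let $t\in I_k$, $j\ne k$ and $|z|\le Cw(t)$. If $N=3$, assume also $0\le z_i\le V_i(t)+C\rho$ for all $i$. We claim that
\begin{equation}\label{key}
|\nabla^2F(z)b_j|\,w_j\le C\omega_{jk}w^a\quad\text{at }t.
\end{equation}
For $N\ge4$ we have $p\le2$, so $w_j\le C(x_{jk}/w)^{p/2}w^{1-p/2}$, and \eqref{key} follows from $|\nabla^2F(z)|\le Cw^{2p-2}$. For $N=3$ the explicit form of $F$ gives $|\nabla^2F(z)b_j|\le Cw^3z_{S_j}$. Moreover
\[
w_jz_{S_j}\le C(w_j^2+\e+\rho w_j)\le C(w_j^2+\e),\qquad w_jz_{S_j}\le Cx_{jk}.
\]
So the left side of \eqref{key} is at most $Cw\min\{x_{jk},x_{jk}^2+\e\}\le C\omega_{jk}w$.

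We have $\cN(V)=\sum_j\nabla F(W_j)-\nabla F(V)$. The mean value theorem and \eqref{key} give $|\cN(V)|\le C\rho w^a$. Also $|\ip V{Z_k}|\le C\e$, since only indices $j\sim k$ with $j\ne k$ contribute. Now \eqref{rem} gives the first estimate. The second follows from $\cL Y_j=(\nabla^2F(W_j)-\nabla^2F(v))Y_j$ and \eqref{key}. For $N=3$ we obtain $|AR|\le C\rho w$, and the last estimate follows from $G*w\le C\Lambda w$.
\end{proof}

\begin{lemma}\label{alt}
If $L$ is balanced, then for every $k$ at least one of the following holds:
\begin{itemize}
\item[(i)] $k\sim k+1$ and $x_k\ge c\e$;
\item[(ii)] $k\not\sim k+1$ and $\Lambda x_k^p\ge c\e$;
\item[(iii)] $N=3$ and, for $j=k-1$ or $j=k$, we have $j\sim j+2$ and $x_jx_{j+1}\ge c\e$.
\end{itemize}
\end{lemma}

\begin{proof}
If $k\sim k+1$, then (i) follows from $T_k\le Cx_k$. Let $k\not\sim k+1$, so that $N\le4$. We bound each product $P_i^+P_i^-$ in \eqref{PP}, using \eqref{green}, \eqref{pos} and $P_i^\pm\le Cx_k^{1/2}$.

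Let $N=4$. By symmetry we may assume $i\notin S_{k+1}$. On $[s_k,\infty)$ we have $v_i\le C(w_k+\rho+\sum_{n\ge k+2}w_n)$. By \eqref{elem},
\[
P_i^+P_i^-\le C\int_{s_k}^\infty w_kv_iw^2\le C(L_kx_k^2+\rho x_k+X^2)\le C\Lambda x_k^2+o(\e).
\]
This gives (ii).

Let $N=3$. Let $j\le k<l$ be the indices closest to $k$ with $i\in S_j\cap S_l$; if one of them does not exist, the corresponding terms below are absent. On $[s_k,\infty)$ we have $F_i(v)\le C(w_k^2+\rho^2+\sum_{n\ge l}w_n^2)w^3$. Hence
\[
P_i^+\le C\big(L_kx_k^{5/2}+\rho^2+w_l(s_k)\big).
\]
The same bound holds for $P_i^-$ with $w_j$ in place of $w_l$. Therefore $P_i^+P_i^-\le C(\Lambda x_k^3+\rho^2+x_{jl})$. Since $\rho^2=o(\e)$, and $x_{jl}\le X^3=o(\e)$ when $l-j\ge3$, either (ii) or (iii) holds.
\end{proof}

We now differentiate $T=(T_k)$ with respect to $L$. Fix $0\le\vartheta\in C_c^\infty(-1,1)$ with $\int\vartheta=1$. For $\xi\in\ell^\infty$ choose $\eta$ with $\eta'=\sum_k\xi_k\vartheta(\cdot-s_k)$. Then $\eta$ equals a constant $\tau_k$ on $[s_{k-1}+1,s_k-1]$, and $\tau_{k+1}-\tau_k=\xi_k$. Put
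\[
\cC f=\cL(\eta f)-\eta\cL f=-\eta''f-2\eta'f'.
\]
From now on $\mathbb L$ is the operator of Lemma \ref{linear} with $J=\nabla^2F(v)$.

\begin{lemma}\label{diff}
Near any $L$ satisfying \eqref{region}, the map $T$ is $C^1$ from $\ell^\infty$ to $\ell^\infty$. Its derivative is given by a matrix $M$ with $|M_{kl}|\le Ce^{-|k-l|}$. If $\xi$ has finite support and $\mathbb L(\varphi,\dot\alpha)=(\cC v',0)$, then
\begin{equation}\label{hess}
-\xi\cdot M\xi=\ip{\cC v'}\varphi-\int(\eta')^2|v'|^2.
\end{equation}
\end{lemma}

\begin{proof}
Take the centers $t_k+\tau_k$ for $L+\xi$. Then $\tilde v(t)=v^{\bb,L+\xi}(t+\eta(t))$ solves
\[
-\frac1{1+\eta'}\Big(\frac{\tilde v'}{1+\eta'}\Big)'+\dd^2\tilde v-\nabla F(\tilde v)=\sum_k\alpha_kZ_k,\qquad\ip{\tilde v}{Z_k}=0.
\]
By the implicit function theorem and the uniqueness in Lemma \ref{reduce}, $(\tilde v,\alpha)\in W^{2,\infty}\times\ell^\infty$ is a $C^1$ function of small $\xi$. Its derivative at $0$ in the direction $\xi$ is $\mathbb L^{-1}(\cC v',0)=(\varphi,\dot\alpha)$. Differentiating the energy gives
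\[
-(M\xi)_k=v'\cdot\varphi'-v''\cdot\varphi-\eta'|v'|^2\quad\text{on }[t_k+1,t_{k+1}-1].
\]
By \eqref{weight}, $|(M\xi)_k|\le C\sup_le^{-|k-l|}|\xi_l|$, which proves the assertion on the matrix. Multiplying by $\eta'$ and integrating by parts gives \eqref{hess}.
\end{proof}

The next proposition is the key estimate. Here $|\xi|$ is the $\ell^2$ norm, and
\[
H(\xi)=\sum_{j<l,\ j\sim l}x_{jl}(\tau_l-\tau_j)^2+\Lambda\sum_kx_k^p\xi_k^2.
\]

\begin{proposition}\label{convex}
Assume \eqref{region}. For all finitely supported $\xi$,
\[
-\xi\cdot M\xi\ge cH(\xi)-o(\e_*)|\xi|^2.
\]
\end{proposition}

\begin{proof}
We call a quantity \emph{negligible} if it is $o(H(\xi)+\e_*|\xi|^2)$. By the Cauchy--Schwarz inequality, for fixed $\theta>0$,
\begin{equation}\label{sum}
\sum_{j<l}(l-j)x_{jl}^\theta(\tau_l-\tau_j)^2\le C\sum_kx_k^\theta\xi_k^2.
\end{equation}
For $N=3$, Young's inequality gives $\e x_k\le\Lambda^{-1/3}(\Lambda x_k^3+\e^{3/2})$. Hence
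\begin{equation}\label{young}
\e\sum_kx_k\xi_k^2\ \text{ is negligible if }N=3.
\end{equation}

\emph{Step 1. An identity.} Put
\[
d_j=\eta-\tau_j,\quad\psi=\sum_jd_jY_j,\quad f=\sum_jd_j\cL Y_j,\quad q_k=\ip\psi{Z_k}.
\]
The function $\psi$ decays exponentially, and $\cL\psi=\cC V'+f$. So $\mathbb L(\varphi-\psi,\dot\alpha)=(\cC R'-f,-q)$. By Lemma \ref{linear},
\[
\|\varphi-\psi\|_{W^{2,2}}+|\dot\alpha|\le C\Theta,\qquad\Theta:=\|\cC R'\|_2+\|f\|_2+|q|.
\]
Since $\ip\varphi{Z_k}=0$, expanding $\ip{\cL(\varphi-\psi)}{\varphi-\psi}$ gives
\[
\ip{\cC v'}\varphi=\ip{\cL\varphi}\varphi=2\ip{\cC v'}\psi-\ip{\cC V'}\psi-\ip f\psi+O(\Theta^2).
\]
For $y=v'$ or $y=V'$, integration by parts yields
\[
\ip{\cC y}\psi=\int(\eta')^2y\cdot V'+\frac12\sum_j\int d_j^2\,(y\cdot\cL Y_j-Y_j\cdot\cL y).
\]
Let $a_{jl}=\ip{\cL Y_j}{Y_l}$. From $2d_jd_l=d_j^2+d_l^2-(\tau_l-\tau_j)^2$ we get
\[
\ip f\psi=\frac12\sum_j\int d_j^2\,(V'\cdot\cL Y_j+Y_j\cdot\cL V')-\sum_{j<l}a_{jl}(\tau_l-\tau_j)^2.
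\]
Inserting these formulas into \eqref{hess}, we obtain
\begin{equation}\label{ident}
\begin{split}
-\xi\cdot M\xi={}&\sum_{j<l}a_{jl}(\tau_l-\tau_j)^2+\sum_j\int d_j^2\,(R'\cdot\cL Y_j-Y_j\cdot\cL v')\\
&-\int(\eta')^2|R'|^2+O(\Theta^2).
\end{split}
\end{equation}

\emph{Step 2. All terms in \eqref{ident} except the first sum are negligible.} We have $|d_j|\le\sum_{k\ne j}|\tau_k-\tau_j|\mathbf 1_{I_k}$. By Lemma \ref{fine} and the Cauchy--Schwarz inequality,
\[
\|f\|_2^2+\sum_j\int d_j^2|R'||\cL Y_j|\le C\rho\sum_{j\ne k}\omega_{jk}(\tau_k-\tau_j)^2.
\]
By \eqref{sum}, this is $O(\rho^2)|\xi|^2$ for $N\ge4$. For $N=3$ it is at most $C\sum(\e x_k+\e^{47/30})\xi_k^2$, which is negligible by \eqref{young}.

Next, $\cL v'=\sum\alpha_kZ_k'$. The products $\ip{Y_j}{Z_k}$ and $\ip{Y_j}{Z_k'}$ are $O(x_{jk})$ and vanish unless $j\sim k$. So $|q|^2\le CXH(\xi)$, and the term containing $\cL v'$ is $O(\rho)H(\xi)$.

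Finally, $w^2\le CX$ on the support of $\eta'$. By Lemma \ref{fine}, $\|\cC R'\|_2^2+\int(\eta')^2|R'|^2$ is $O(\rho^2)|\xi|^2$ for $N\ge4$ and $O(\Lambda^2\e^{5/3})|\xi|^2$ for $N=3$.

\emph{Step 3. Distant pairs.} By \eqref{elem}, $|a_{jl}|\le C(l-j)x_{jl}$. So the following pairs $j<l$ make a negligible contribution, both to the first sum in \eqref{ident} and to the first sum in $H$:
\begin{itemize}
\item for $N\ge4$, those with $l-j\ge2$, since $X^2=o(\e)$;
\item for $N=3$, those with $l-j\ge5$, since $X^5=O(\e^{5/3})$;
\item for $N=3$, those with $j\sim n\sim l$ for some $j<n<l$, since then $x_{jl}=O(\e^2)$.
\end{itemize}
We discard these pairs.

\emph{Step 4. Remaining pairs with $j\sim l$.} Since $AY_j=\nabla^2F(W_j)Y_j$,
\[
a_{jl}=-\ip{AY_j}{Y_l}-\int\big(\nabla^2F(v)-\nabla^2F(W_j)-\nabla^2F(W_l)\big)Y_j\cdot Y_l.
\]
The first term equals $(b_j\cdot b_l)\int U_j^{2p-1}U_l''$. By dominated convergence it is at least $cx_{jl}$.

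For the second term, note that $v-W_n=O(X^{1/2}+\rho)$ on $I_n$. If $j<n<l$, then $N=3$ and $S_n$ is disjoint from $S_j$ or from $S_l$, so $\nabla^2F(W_n)b_j\cdot b_l=0$. By H\"older continuity of $\nabla^2F$, the integrand is $O(\e^\theta x_{jl})$ on $[s_{j-1},s_l]$ for some $\theta>0$. This interval has length $O(\Lambda)$, and the integral over its complement is $O(Xx_{jl})$. Hence $a_{jl}\ge cx_{jl}$.

\emph{Step 5. Remaining pairs with $j\not\sim l$.} Here $N\le4$ and
\[
a_{jl}=-\int g\,U_j'U_l',\qquad g=\nabla^2F(v)b_j\cdot b_l,
\]
where $g$ is comparable to $(v_{S_j}v_{S_l})^{p-1}$. The contribution of $(t_j,t_l)$ is nonnegative. If $l=j+1$, it is at least $c\Lambda x_j^p$, by \eqref{pos}. We estimate the contribution of $(t_l,\infty)$; that of $(-\infty,t_j)$ is symmetric.

If $N=4$, then $w_lv_{S_j}\le C(X+\rho)$, because $l\not\sim j$. So this contribution is at most $C\rho\int_{t_l}^\infty w_j=O(\rho^2)$, which is $o(\e)$.

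If $N=3$, then $v_{S_j}^2\le C(w_j^2+\rho^2+\sum_nw_n^2)$, where $n$ runs over the indices with $n\sim j$ and $n\ne j$; in particular $n\ne l$. By \eqref{elem} the contribution is at most
\[
C\Big(x_{jl}^3+\rho^2X+\sum_n|n-l|\,x_{jn}x_{nl}\Big).
\]
Multiply by $(\tau_l-\tau_j)^2$ and sum over the pairs. The first term gives $O(H/\Lambda)$, by \eqref{sum}. The second gives $O(\e^{5/3})|\xi|^2$. In the third we use
\[
(\tau_l-\tau_j)^2\le2(\tau_n-\tau_j)^2+2(\tau_l-\tau_n)^2.
\]
Summing first over $l$ in one part and first over $j$ in the other, we get at most $CXH(\xi)+C\e\sum x_k\xi_k^2$. This is negligible by \eqref{young}.

Steps 4 and 5 recover a fixed multiple of every term of $H$ that was not discarded. Indeed, when $k\sim k+1$, the term $\Lambda x_k^p\xi_k^2$ is smaller than $x_k\xi_k^2$. The proposition follows.
\end{proof}

\begin{proposition}\label{stable}
For small $\e$ there are $\gamma_\e\in(0,1)$ and $C_\e$ such that any two balanced sequences $L,\tilde L$ for the same code satisfy
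\[
|L_k-\tilde L_k|\le C_\e\sup_le^{-\gamma_\e|k-l|}\,|T_l(L)-T_l(\tilde L)|.
\]
In particular, the sequence in Proposition \ref{exist} is the only solution of $T_k(L)=\e$, $k\in\Z$.
\end{proposition}

\begin{proof}
Let $H^s$ and $M^s$ correspond to $(1-s)L+s\tilde L$, and put $\bar M=\int_0^1M^sds$. We claim that
\begin{equation}\label{lowH}
\int_0^1H^s(\xi)\,ds\ge c\e_*|\xi|^2.
\end{equation}
For $N\ge4$, the code decides which of (i), (ii) in Lemma \ref{alt} holds. So it holds at both ends of the segment, hence along it, and $H^s\ge c\e|\xi|^2$.

Let $N=3$. In cases (i) and (ii), $H^0$ contains a term that is at least $c\e\xi_k^2$. In case (iii), $\max\{x_j,x_{j+1}\}\ge c\e^{1/2}$, and $H^0$ contains
\[
x_jx_{j+1}(\xi_j+\xi_{j+1})^2+\Lambda x_j^3\xi_j^2+\Lambda x_{j+1}^3\xi_{j+1}^2\ge c\Lambda\e^{3/2}(\xi_j^2+\xi_{j+1}^2).
\]
Each term is used a bounded number of times, so $H^0\ge c\Lambda\e^{3/2}|\xi|^2$. Since $\|L-\tilde L\|_\infty\le C\Lambda$, we have $H^s\ge cH^0$ for $0\le s\le1/\Lambda$. This proves \eqref{lowH}.

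By Proposition \ref{convex}, $-\xi\cdot\bar M\xi\ge c\e_*|\xi|^2$ on $\ell^2$. We conclude by the Combes--Thomas argument \cite{CT}. By Lemma \ref{diff}, conjugation by the weight $(e^{-2\gamma|l-k|})_l$ changes $\bar M$ by $O(\gamma)$ in the operator norm of $\ell^2$. So the conjugated operator is still coercive for $\gamma=c'\e_*$ with $c'$ small. The weighted sequence $L-\tilde L$ lies in $\ell^2$, and $\bar M(L-\tilde L)=T(L)-T(\tilde L)$. The estimate follows with $\gamma_\e=\gamma$.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

Let $\e=-D/|\mathbb S^{N-1}|$. Denote by $v^\bb$ the solution of \eqref{ode} given by Proposition \ref{exist}, normalized by $t_0=0$, and by $L^\bb$ its sequence of gaps. In the variable $t$, a $\sigma$-tower is a function $v$ with $\|v-V\|_\infty\le\sigma$ and $e^{-L_k}\le\sigma$ for some centers $t_k$. For small $\e$, every $v^\bb$ is a $\sigma/2$-tower. For small $\sigma$, the peaks of a $\sigma$-tower determine its code up to a shift.

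We shall consider functions $v\in C^2(\R)$ satisfying
\begin{equation}\label{approx}
|\cN(v)|+|E(v)+\e|\le\nu\quad\text{on }\R,\qquad\nu\le\e/2.
\end{equation}
For such $v$ we have $\dd^2|v|^2\ge\e$. Hence $|v|''\ge\frac{\dd^2}4|v|$ wherever $|v|\le c_0$, for a fixed $c_0>0$. By comparison with $\cosh(\dd t/2)$,
\begin{equation}\label{gap}
\text{every interval on which }|v|\le c_0\text{ has length at most }C\Lambda.
\end{equation}

\begin{lemma}\label{shadow}
Let $\sigma$ and then $\e$ be small. There are $\nu,\gamma>0$ such that the following hold for every $\sigma$-tower $v$ with code $\bb\in\cB_0^\Z$ that satisfies \eqref{approx}.
\begin{itemize}
\item[(1)] If the left side of \eqref{approx} vanishes, then $v$ is a translate of $v^\bb$.
\item[(2)] If it is $O(e^{-t})$ as $t\to+\infty$, then $v(t)-v^\bb(t+a)=O(e^{-\gamma t})$ for some $a\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
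The function $a\mapsto\int U(t)\zeta(t-a)\,dt$ has a simple zero at $0$. So, by the intermediate value theorem, we can move each $t_k$ slightly to make $v$ centered. The gaps $L$ are bounded by \eqref{gap}. In case (1), Lemma \ref{reduce} gives $v=v^{\bb,L}$. Then $L=L^\bb$ by \eqref{redeq} and Proposition \ref{stable}.

In case (2), \eqref{compare} shows that $v-v^{\bb,L}$ and its derivative are $O(\nu)$ on $\R$ and $O(e^{-\gamma_0t})$ as $t\to+\infty$. Hence $T_k(L)-\e$ is $O(\nu)$ for all $k$, and $O(e^{-k})$ as $k\to+\infty$. For small $\nu$, $L$ is therefore balanced. By Proposition \ref{stable}, $\xi=L^\bb-L$ is $O(C_\e\nu)$ and decays exponentially as $k\to+\infty$.

Define $\eta$ from $\xi$ as in Section 4, normalized so that $t_0+\eta(t_0)=0$. As $t\to+\infty$, $\eta$ converges exponentially to a limit $a$, and $\eta',\eta''$ decay exponentially. For small $\nu$, the function $\tilde v(t)=v^\bb(t+\eta(t))$ is centered with respect to $(t_k)$, and $|\cN(\tilde v)|\le C(|\eta'|+|\eta''|)$. Applying \eqref{compare} to $v$ and $\tilde v$ proves (2).
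\end{proof}

\begin{lemma}\label{decomp}
Let $\cB_0=\cB$ and
\[
\Gamma=\{0\}\cup\{(bU(s),bU'(s)):\ b\in\cB,\ s\in\R\}.
\]
For every small $\sigma>0$ there is $\nu_0>0$, independent of $\e$, with the following property. If $\e$ is small, $v$ satisfies \eqref{approx}, and $(v,v')$ stays within distance $\nu_0$ of $\Gamma$, then $v$ is a $\sigma$-tower with code in $\cB^\Z$.
\end{lemma}

\begin{proof}
Fix a large $r$, and let $o(1)$ refer to $\nu_0,\e\to0$. By continuous dependence on initial data, on every interval of length $4r$ the function $v$ is $o(1)$-close to $0$ or to some $bU(\cdot-a)$ with $b\in\cB$. So the set where $|v|\ge\frac12\min_\cB|b|U(0)$ splits into clusters of bounded diameter. Each cluster has a center $t_k$ and a type $b_k$ such that $v=b_kU_k+o(1)$ on $[t_k-r,t_k+r]$. Different centers are at distance at least $r/2$.

If $t$ is at distance at least $r$ from all centers, then the bubble that approximates $v$ near $t$ cannot have its peak within $r/2$ of $t$. Thus $|v(t)|\le CU(r/2)+o(1)$. By \eqref{gap}, there are infinitely many centers in both directions. It remains to take $r$ large and then $\nu_0$ and $\e$ small.
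\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Existence in (1) and the statement about components follow from Proposition \ref{exist}, \eqref{redeq} and Lemma \ref{reduce}. Uniqueness is Lemma \ref{shadow}(1). For $N\ge5$, note here that a nonnegative solution which is a $\sigma$-tower is positive. By Lemma \ref{cone}, it therefore also solves the equation with the extended $F$.

For (2), the Arzel\`a--Ascoli theorem and uniqueness show that $v^\bb$ and $L^\bb_0$ depend continuously on $\bb$. By uniqueness again, $v^\bb(\cdot+L_0^\bb)$ is the solution belonging to the shifted code. Near each peak the condition $\ip{v^\bb}{Z_k}=0$ has exactly one solution $t_k$, since $v^\bb$ is $C^1$-close to a bubble there. Thus a solution determines its centers and its code. Consequently $(\bb,s)\mapsto v^\bb(\cdot+s)$ is a continuous bijection from the compact suspension with roof $L_0^\bb$ onto $\cM_D$, and it conjugates the flows. The roof is comparable to $\Lambda$ by \eqref{region}.

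For (3), let $u$ be a positive solution with invariant $D$. By Proposition \ref{sym} it is radial, and $v\in\cX$. By compactness and Lemma \ref{zero}, for small $\e$ every element of $\cX$ with energy $-\e$ stays within $\nu_0/2$ of $\Gamma$. Lemmas \ref{decomp} and \ref{shadow}(1) complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The alphabet is finite by Lemma \ref{generic}. By \eqref{avg}, every limit of translates of $\bar v$ at $+\infty$ lies in $\cX$ and has energy $-\e$. So for large $t$, $(\bar v,\bar v')$ is within $\frac34\nu_0$ of $\Gamma$, and the extension of $F$ agrees with $F$ along $\bar v$.

Choose $a_n\to+\infty$ with $\bar v(\cdot+a_n)\to v^\infty$ in $C^2_{loc}$. Using a fixed cutoff on $[a_n,a_n+1]$, join $v^\infty(\cdot-a_n)$ on the left to $\bar v$ on the right. For large $n$, the resulting function satisfies the hypotheses of Lemma \ref{decomp}, and then those of Lemma \ref{shadow}(2). Hence $\bar v(t)-v^\bb(t+a)=O(e^{-\gamma t})$ for some $\bb$ and $a$. Since $|v^\bb|\ge\sqrt\e/\dd$, Proposition \ref{sym}(2) gives the first assertion.

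Asymptotic solutions have the same peaks for large $t$, so their codes have the same tail. Conversely, let $b_k=b_k'$ for all large $k$. The map $\bb\mapsto v^\bb$ is uniformly continuous. So the translates of $v^\bb$ and $v^{\bb'}$ that put the $n$-th center at $0$ differ by $o(1)$ in $C^2_{loc}$ as $n\to\infty$. Join the first on the left to the second on the right. For large $n$ this produces a $\sigma$-tower with code $\bb$, up to a shift, to which Lemma \ref{shadow}(2) applies. Thus $v^{\bb'}$ is asymptotic to a translate of $v^\bb$.
\end{proof}

\section{Proof of Theorem \ref{th3} and Corollary \ref{cor}}

Let $m=2$, $\mu_1\le\mu_2$ and $a=p-1$. For a positive vector $z$ with $y=\log(z_2/z_1)$, we have
\begin{equation}\label{h}
\frac{F_1(z)}{z_1}-\frac{F_2(z)}{z_2}=(z_1z_2)^{a}h(y),\qquad h(y)=2\beta\sinh y+\mu_1e^{-ay}-\mu_2e^{ay}.
\end{equation}
The quotient $F_1(z)/z_1$ is homogeneous of positive degree. So positive types correspond to the zeros of $h$, and nondegenerate ones to simple zeros. With $y_0=\frac12\log(\mu_2/\mu_1)$, we have for $y>0$
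\[
h(\pm y)=\pm2\big(\beta-g_\pm(y)\big)\sinh y,\qquad g_\pm(y)=\sqrt{\mu_1\mu_2}\,\frac{\sinh(ay\pm y_0)}{\sinh y}.
\]
Thus $\beta_*=\sup g_-$ and, for $N=3$, $\beta^*=\inf g_+$.

\begin{proof}[Proof of Theorem \ref{th3}]
(1) Here $N\ge4$, so $a\le1$ and $(\log g_+)'=a\coth(ay+y_0)-\coth y\le0$. Since $\beta\ge\sup g_-$, there is $y_*\in[0,+\infty]$ such that $h\le0$ to the left of $y_*$ and $h\ge0$ to its right.

The solution is radial by Proposition \ref{sym}. As in \cite{CWY}, we use the Wronskian. Put $y(t)=\log(v_2/v_1)$ and $\mathcal W=v_1v_2y'$. By \eqref{h}, $\mathcal W'=(v_1v_2)^ph(y)$. Suppose $y$ is not constant. After reversing time if necessary, there is $t_0$ with $y(t_0)\ne y_*$ at which $y'\ne0$ points away from $y_*$. Then $|\mathcal W|$ is nondecreasing for $t\ge t_0$. Since $v$ is bounded, $|y'|\ge c$ there, so $y$ is unbounded. Since $|y'|<2\dd$, we also get $v_1v_2\ge c$, so $y$ is bounded. This contradiction shows that $v_2/v_1$ is constant. By Theorem \ref{thA}, $u$ is synchronized.

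(2) As a nontrivial sum of at most four exponentials, $h$ has at most three real zeros, counted with multiplicity.

If $N\ge5$, then $h(\pm\infty)=\pm\infty$. Choose $y>0$ with $\beta<g_-(y)\le g_+(y)$. Then $h(-y)>0>h(y)$, so $h$ has three simple zeros. These give all the admissible types.

If $N=4$, then $h(y)=(\beta-\mu_2)e^y+(\mu_1-\beta)e^{-y}$ has one zero, which is simple. The types $(\mu_1^{-1/2},0)$ and $(0,\mu_2^{-1/2})$ are admissible and nondegenerate, because $\beta/\mu_i<1$.

If $N=3$, the types $(\mu_1^{-1/4},0)$ and $(0,\mu_2^{-1/4})$ are always admissible and nondegenerate. When $\beta=\beta^*$ we take these two as $\cB_0$. It remains to count the zeros of $h$ for $\beta\ne\beta^*$.

If $\mu_1=\mu_2$, then $h=2(\beta-2\mu_1\cosh y)\sinh y$ and $\beta^*=2\mu_1$. So there is one simple zero for $\beta<\beta^*$, and there are three for $\beta>\beta^*$. Let $\mu_1<\mu_2$. Then $h(0)<0$ and $h(\pm\infty)=\mp\infty$. Wherever $g_->0$ we have $(\log g_-)'=2\coth(2y-y_0)-\coth y>0$. So $h$ has exactly one negative zero, and it is simple. If $\beta<\beta^*$, there is no other zero. If $\beta>\beta^*$, then $h$ is positive somewhere on $(0,\infty)$, so it has two further zeros, and all three are simple.
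\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In every case $\cB_0$ has at least two elements, and their supports cover $\{1,2\}$. The tails of codes form a continuum of classes modulo shift. Each class contains a code in which all types occur, and this code gives a positive solution. Solutions with different tails have different sequences of peaks, so they are not asymptotic. This proves (1).

By Theorem \ref{th1}(2), assertion (2) follows from the corresponding properties of the full shift. For (3), choose a code whose forward half contains every finite word. Its forward orbit in the suspension accumulates at every point. For $N=3,4$, these limits include the two semitrivial solutions with constant codes, which proves the statement following the corollary.
\end{proof}

\end{document}
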